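\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\hO}{\widehat{\Omega}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
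\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\TW}{\operatorname{TW}}

\title{Virtual classes and Donaldson--Thomas invariants for the bounded derived category of a Gorenstein scheme.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct canonical virtual fundamental classes on fine moduli spaces of sheaves and complexes over projective Gorenstein surfaces and Calabi--Yau or Fano threefolds. The singularities are otherwise arbitrary, and the objects need not be perfect. The classes are preserved by derived equivalences. In a flat family, their specialization depends only on the special fiber and the formal deformation of a neighborhood of its singular locus. For a Calabi--Yau threefold we show that the class is a zero-cycle whose degree is a weighted Euler characteristic.
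\end{abstract}

\section{Introduction}

One way to obtain numbers from a derived category is to integrate over a moduli space of its objects. This requires a compact moduli space and a virtual fundamental class \cite{LT, BF}. On a smooth surface, or a smooth Calabi--Yau or Fano threefold, both are available \cite{Thomas, HT}. On a singular scheme $X$ the two requirements conflict. Perfect complexes have a good deformation theory, but their moduli are rarely compact. The missing limits are supplied by Lowrey's stack $\mathcal{M}_{\mathrm{D}^b(X)}$ of pseudo-coherent objects \cite{Lowrey}, which was introduced with such intersection theory in mind. At these limits $\Ext^i(E,E)$ is typically non-zero for infinitely many $i$, and the usual construction of a virtual class fails.

Earlier work avoids the non-perfect objects. Perfect complexes on a singular Calabi--Yau scheme carry a shifted symplectic form \cite{PTVV, BD, LM}. For normal crossing degenerations, compactness is restored by passing to expansions of $X$ \cite{LW, MR, Sheshmani}. In this paper we keep both $X$ and its moduli spaces, and change the construction of the class.

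Let $X$ be a complex projective Gorenstein scheme of pure dimension $n$. It may be reducible or non-reduced, and its singularities need not be isolated, complete intersections, or smoothable. We work with \emph{admissible} moduli spaces (Definition \ref{admissible}). These include fine moduli spaces of stable sheaves when $n\le 2$, when $n=3$ and $\omega_X\cong\sO_X$, and when $n=3$ and the polarization is $\omega_X^{-1}$.

\begin{theorem}\label{A}
An admissible moduli space $M$ carries a canonical class $[M]^{\vir}\in A_*(M)$. On the open set of perfect objects, it is the virtual class of any perfect obstruction theory with obstruction sheaf $\mathcal{E}xt^2(E,E)$. It is preserved by equivalences of dg categories $\mathrm{Perf}(X)\simeq\mathrm{Perf}(X')$.
\end{theorem}

\noindent Here $\mathcal{E}xt^2$ is taken relative to $M$. No such class can be invariant under all deformations of $X$, since two smoothings of one threefold can have different invariants (Example \ref{cone}). Our second theorem shows that the failure is local. A \emph{local deformation} of $X$ is a polarized formal deformation $\sU$ of an open set $U$ containing the singular locus. It need not extend to $X$.

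\begin{theorem}\label{B}
Every local deformation $\sU$ determines a class $[M]^{\vir}_{\sU}\in A_*(M)$. This class is unchanged by shrinking $U$, and equals $[M]^{\vir}$ if $\sU$ is trivial. Let $\sX\to T$ be a flat projective Gorenstein family over a smooth curve, and $M\to T$ an admissible relative moduli space. Then there is a class $[M/T]^{\vir}$ such that
\[
 c^![M/T]^{\vir}=[M_c]^{\vir}_{\sU_c}\qquad\text{for all }c\in T,
\]
where $\sU_c$ is the local deformation of the fiber $\sX_c$ induced by $\sX$.
\end{theorem}

\noindent If $M\to T$ is proper, integrals over the canonical class are therefore constant in families that are formally trivial near the singular locus. Further, the invariants of a smoothing are computed on the singular fiber from the local smoothing alone, and the same recipe gives invariants when no global smoothing exists. Theorem \ref{smoothing} shows that these do not change when the local smoothing is varied over a smooth base.

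Our last theorem extends Behrend's formula \cite{Behrend}. It says that the new invariants are additive over stratifications of $M$, as is needed for them to be studied in a motivic Hall algebra.

\begin{theorem}\label{C}
Let $n=3$ and $\omega_X\cong\sO_X$, and let $M$ be a fine moduli space of simple objects. Then $[M]^{\vir}\in A_0(M)$. There is a canonical constructible function $\nu:M\to\mathbb{Z}$, equal to Behrend's function at perfect objects, such that for projective $M$
\[
 \deg\,[M]^{\vir}=\chi(M,\nu).
\]
The same holds for $[M]^{\vir}_{\sU}$, with a function $\nu_{\sU}$, whenever $\sU$ has one parameter and the volume form extends over it.
\end{theorem}

\noindent The last condition is automatic for isolated singularities, since $U$ can be taken affine.

The idea is as follows. The infinitely many Ext groups of $E$ come from its image in the singularity category $\mathrm{D}^b(X)/\mathrm{Perf}(X)$ of Buchweitz and Orlov \cite{Buchweitz, Orlov}. We model this image by the tail of a resolution, as in Tate--Vogel cohomology \cite{Goichot}. Relative to its tail, $E$ has a two-term obstruction theory, by Serre duality. In the moduli of tails the zero object is an open point, and its closure is a cycle. The virtual class is the virtual pullback of this cycle, in the spirit of \cite{Manolache}. Tails do not form an algebraic stack, so we replace their moduli by formal charts along affine pieces of $M$.

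Several of the tools are borrowed. The charts adapt Schlessinger's hulls \cite{Schlessinger}, using coherent functors as in \cite{Hall}. Lemma \ref{regular} is in the manner of Elkik \cite{Elkik}, and the dimension count in \S\ref{CY} is modeled on \cite{GL}. The passage from a Lagrangian cone to an Euler characteristic is Behrend's. For local rings, the deformations of a module and of its Cohen--Macaulay approximation were compared by Ile \cite{Ile}.

Outside the Calabi--Yau case we do not claim that the class has pure dimension. We also do not treat fixed determinants, strictly semistable objects, or wall-crossing.

\subsection{Notation}

Throughout, $T=\spec\Lambda_0$ is a point or a smooth affine curve over $\C$. The morphism $\sX\to T$ is flat and projective, with Gorenstein fibers of pure dimension $n$, dualizing line bundle $\omega$, ample bundle $\sO(1)$ and non-smooth locus $\Sigma$. We write $X$ for $\sX$ when $T$ is a point. A local deformation is an open set $U\supset\Sigma$ with a flat formal deformation $\sU$ of $(U,\sO(1))$ over $\Lambda=\Lambda_0[[t]]$, where $t=(t_1,\dots,t_r)$. The canonical class is the case $r=0$.

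We use intersection theory for schemes of finite type over a regular ring \cite[\S20.1]{Fulton}. For a sequence of functions $f$, the refined Gysin map to their zero locus is $f^!$. For a single function it is defined on cycles: a subvariety goes to the divisor of $f$, or to zero if $f$ vanishes on it.

\section{The language of tails.}

A \emph{family} over a $T$-scheme $M$ is a pseudo-coherent complex $E$ on $\sX\times_TM$ of finite Tor-amplitude over $M$. It is \emph{versal} if its classifying morphism is formally smooth. That is, given a square-zero extension $R\to R_0$ over $\Lambda_0$ and a morphism $\spec R_0\to M$, every deformation to $R$ of the pullback of $E$ is induced by an extension $\spec R\to M$.

In this section and the next, $E$ is a versal family over an affine scheme $S=\spec A$ of finite type.

\subsection{Three dg algebras.}

Choose a finite affine cover $\{X_i\}$ of $\sX$ such that $U$, $U\setminus\Sigma$ and $\sX\setminus\Sigma$ are unions of members. For a quasi-coherent sheaf $F$, the Thom--Whitney complex
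\[
 \TW(F)\subset\prod_{\sigma\ne\emptyset}\Gamma\Big(\bigcap_{i\in\sigma}X_i,F\Big)\otimes\Omega^\bullet(\Delta^\sigma)
\]
consists of the polynomial forms compatible with restriction to faces. It is bounded, is exact in $F$, computes $R\Gamma(F)$, and surjects onto the complex of any subcollection of the cover. Let $\sA$ be the dg category with objects $\sO(a)$ and morphisms $\TW(\sO(b-a))$. These objects generate, so the derived category of $\sA\otimes R$ is that of $\sX_R$ for every $\Lambda_0$-algebra $R$.

Resolve $E$ by a bounded above complex $(P\otimes A,\alpha_0)$, where each $P^j$ is a finite sum of bundles $\sO(a)$. For a $\Lambda_0$-module $I$ put
\[
 \fg(I)=\Hom_{\sA}(P,P\otimes I),\qquad \ff(I)=\bigcup_k\Hom_{\sA}(P,P^{\ge-k}\otimes I).
\]
For a $\Lambda$-module $I$ killed by a power of $(t)$, define $\fg_{\sU}(I)$ and $\ff_{\sU}(I)$ in the same way on $\sU$, and put
\[
 \fh(I)=\fg_{\sU}(I)/\ff_{\sU}(I).
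\]
All of these are exact functors of $I$. For an algebra $R$, both $\fg(R)$ and $\fh(R)$ are dg algebras, and $\ff(R)$ is an ideal. When $I$ is an $A$-module we let $t$ act by zero and use the differential $d_{\alpha_0}=d+[\alpha_0,-]$. Then $\fg(I)$ computes $\RHom(E,E\otimes^LI)$.

\begin{lemma}\label{MC}
Let $R\to A$ be a surjection of $\Lambda_0$-algebras with nilpotent kernel $J$. A lift $\alpha\in\fg^1(R)$ of $\alpha_0$ with $d\alpha+\alpha^2=0$ defines a deformation of $E$. Two lifts defining isomorphic deformations are gauge equivalent under $1+\fg^0(J)$.
\end{lemma}
\begin{proof}
The values of the dg module $P_\alpha=(P\otimes R,d+\alpha)$ are bounded above complexes of flat $R$-modules. Hence its derived restriction to $A$ is $E$. The map $\Hom(P_\alpha,N)\to\RHom(P_\alpha,N)$ is a quasi-isomorphism when $JN=0$, by adjunction, and so for every $N$, by filtering. An isomorphism of deformations is thus represented by a closed map whose reduction is homotopic to $1$. Subtract the boundary of a lift of the homotopy.
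\end{proof}

Let $E_k\subset(P\otimes A,\alpha_0)$ be the perfect subcomplex in degrees $\ge-k$. For a line bundle $L$, the complex $\RHom(E_k,E\otimes L)$ is perfect over $A$. As in \cite[\S\S3.2--3.3]{Lowrey}, the colimit
\[
 Q_L=\varinjlim_k\RHom(E_k,E\otimes L)^\vee
\]
is pseudo-coherent and corepresents $I\mapsto\RHom(E,E\otimes L\otimes^LI)$. Since the fibers are Gorenstein, Grothendieck duality identifies $\RHom(E,E_k\otimes^LI)$ with $\RHom(E_k,E\otimes\omega)^\vee\otimes^LI[-n]$. Passing to the colimit,
\begin{equation}\label{duality}
 \ff(I)\simeq Q_\omega\otimes^L_AI[-n],\qquad \fg(I)\simeq\RHom_A(Q_{\sO},I).
\end{equation}
The next proposition is proved in the appendix.

\begin{proposition}\label{finite}
For every $A$-module $I$, the restriction $\fg(I)/\ff(I)\to\fh(I)$ is a surjective quasi-isomorphism. There is a complex $H_A$ of finite free $A$-modules and a map $H_A\to\fh(A)$ such that $H_A\otimes I\to\fh(I)$ is a quasi-isomorphism for all $I$.
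\end{proposition}

Thus $\fk(I):=\ker(\fg(I)\to\fh(I))$ has the same cohomology as $\ff(I)$. We write $\partial:H^i\fh(I)\to H^{i+1}\ff(I)$ for the connecting map.

\begin{definition}\label{admissible}
A quasi-projective $T$-scheme $M$ with a versal family is admissible if $I\mapsto H^2\ff(I)$ is right exact over each affine open set. In this case $H^2\ff(I)=\Ob\otimes I$, where $\Ob$ is the coherent sheaf $H^{2-n}(Q_\omega)$.
\end{definition}

By (\ref{duality}), right exactness holds if $\Ext^i(E_e,E_e\otimes\omega)=0$ for $i<n-2$ at every point $e$. This covers sheaves when $n\le2$, and anticanonically stable sheaves of positive dimension on a Fano threefold. For $n=3$ it also holds if these groups vanish for $i<0$ and $I\mapsto\Hom(E,E\otimes\omega\otimes I)$ is exact, since $H^0(Q_\omega)$ is then projective and splits off. This covers skyscraper sheaves and, when $\omega$ is trivial, simple objects. Here \emph{simple} means $\Ext^{<0}(E_e,E_e)=0$ and $\Hom(E_e,E_e)=\C$. We now assume that $S$ is admissible.

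\subsection{Thickenings.}

A \emph{thickening} is a $\Lambda_0[t]$-algebra $R$ with a surjection $R\to A$ whose kernel $J$ is nilpotent and contains $t$. No finiteness is assumed. A \emph{tail} on $R$ is a solution $\tau\in\fh^1(R)$ of $d\tau+\tau^2=0$ lifting the image of $\alpha_0$, up to gauge equivalence under $1+\fh^0(J)$. Let $\sT$ be the category of thickenings with a tail. Its morphisms are the homomorphisms over $A$ preserving the tail. Exactness of $\fh$ gives two standard facts.
\begin{enumerate}
\item[(T1)] Given $R_1\to R_0\leftarrow R_2$ in $\sT$ with the first map surjective, $R_1\times_{R_0}R_2$ has a tail for which both projections are morphisms.
\item[(T2)] Along a square-zero extension with kernel $I$, the obstruction to lifting $\tau$ lies in $H^2(\fh(I),d_\tau)$ and is natural in $I$. The group $H^1(\fh(I),d_\tau)$ acts transitively on the lifts.
\end{enumerate}
Give $t$ weight two by setting $R_{(k)}=\sum_j(t)^jJ^{k-2j}$, where $J^a=R$ for $a\le0$. Let $\sT_k$ consist of the objects with $R_{(k+1)}=0$. Thus $R\in\sT_1$ means that $J^2=0$ and $t=0$.

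For $R\in\sT_1$, lift $\tau$ to an element $\alpha\in\fg^1(R)$ over $\alpha_0$. The curvature $d\alpha+\alpha^2$ is a cocycle in $\fk^2(J)$. Its class
\[
 \ob(R)\in\Ob\otimes J
\]
is well defined and functorial. Every cocycle representing it is the curvature of some lift.

\begin{lemma}\label{sub}
Let $R\in\sT_1$ and let $I\subset J$ be a submodule. If $x\in\Ob\otimes I$ maps to $\ob(R)$, there is an injective morphism $R'\to R$ in $\sT_1$ such that $R'$ has ideal $I$ and $\ob(R')=x$.
\end{lemma}
\begin{proof}
Choose $\alpha$ whose curvature is a cocycle in $\fk^2(I)$ representing $x$. Over $R/I$ it defines a deformation of $E$. By versality and Lemma \ref{MC}, it is there gauge equivalent to $\sigma(\alpha_0)$ for some section $\sigma:A\to R/I$. Lift the gauge transformation to $R$ and apply it. The curvature does not change, since $J^2=0$. Now $\alpha$ has coefficients in the preimage $R'$ of $\sigma(A)$.
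\end{proof}

\begin{corollary}\label{maps}
For $R_1,R_2\in\sT_1$, any linear map $\phi:J_1\to J_2$ carrying $\ob(R_1)$ to $\ob(R_2)$ is induced by a morphism.
\end{corollary}
\begin{proof}
Apply the lemma to $R_1\times_AR_2$ and the graph of $\phi$.
\end{proof}

\section{Charts.}

Fix generators $o_1,\dots,o_m$ of $\Ob$.

\begin{definition}
A chart is a Noetherian $\Lambda$-algebra $B$, complete along the kernel $J$ of a surjection $B\to A$, together with compatible tails on the $B/J^k$ and elements $s_1,\dots,s_m$, such that:
\begin{enumerate}
\item[(C1)] morphisms $B\to R$ lift along every surjection $R'\to R$ in $\sT$;
\item[(C2)] $J=(s,t)$ and $\ob(B/B_{(2)})=\sum o_i\otimes s_i$;
\item[(C3)] if $R\in\sT_1$ and $\ob(R)=\sum o_i\otimes v_i$, some morphism $B\to R$ sends each $s_i$ to $v_i$.
\end{enumerate}
\end{definition}

\subsection{Existence and uniqueness}

\begin{proposition}\label{chart}
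A chart exists. Any two are isomorphic by an isomorphism that preserves the $s_i$ modulo $J^2+(t)$.
\end{proposition}
\begin{proof}
By (C3) and (C1), two charts admit such morphisms in both directions. These are surjective by (C2). A surjective endomorphism of a Noetherian ring is bijective, which gives uniqueness.

For existence, call $R\in\sT_k$ \emph{projective} if every surjection onto it in $\sT_k$ has a section. By (T1), morphisms from such an $R$ lift along surjections in $\sT_k$. We construct projective objects $R_k\in\sT_k$ of finite type, with $R_k=R_{k+1}/(R_{k+1})_{(k+1)}$.

{\it 1)} Let $R\in\sT_k$ be of finite type. Consider its extensions in $\sT_{k+1}$ whose kernel is an $A$-module. We claim that one of them, $R^u$, has finitely generated kernel and maps over $R$ to all the others.

Each of the functors $\mathrm{Exal}(R,-)$, $H^1\fh$ and $H^2\fh$ on $A$-modules is the cokernel of a map $\Hom(N_1,-)\to\Hom(N_0,-)$ with $N_0,N_1$ finitely generated. For the last two this is Proposition \ref{finite}. By Yoneda's lemma, the kernel of the obstruction map $\mathrm{Exal}(R,-)\to H^2\fh$ is then a quotient of $\Hom(I_1,-)$ with $I_1$ finitely generated. Write also $H^1\fh$ as a quotient of $\Hom(I_2,-)$. Lift the tail to the tautological extension by $I_1$, adjoin $I_2$ trivially, and add the tautological cocycle in $\fh^1(I_2)$. By (T2) this object maps to every extension by an $A$-module. Its largest quotient in $\sT_{k+1}$ is $R^u$.

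{\it 2)} Let $I_0$ be the ideal of $A^u$, and write $\ob(A^u)=\sum o_i\otimes a_i$. Let $(w_{il})$, $1\le l\le p$, be a matrix whose columns generate the relations among the $o_i$. Put $s_i=(a_i,(w_{il})_l)\in I_0\oplus A^p$. Then $\ob(A^u\oplus A^p)=\sum o_i\otimes s_i$. Lemma \ref{sub} gives a subobject $R_1$ satisfying (C2).

Suppose $\ob(R)=\sum o_i\otimes v_i$, and choose a morphism $\phi:A^u\to R$. Then $\sum o_i\otimes(v_i-\phi a_i)=0$, so $v_i-\phi a_i=\sum_lw_{il}y_l$ for some $y_l$. The linear map $(\phi,y)$ sends $s_i$ to $v_i$. By Corollary \ref{maps}, $R_1$ satisfies (C3).

If $R'\to R_1$ is a surjection in $\sT_1$, right exactness gives lifts $v_i$ of $s_i$ with $\ob(R')=\sum o_i\otimes v_i$. The resulting composite $R_1\to R'\to R_1$ is the identity on $A$ and on the ideal, so it is bijective. Hence $R_1$ is projective.

{\it 3)} Given $R_k$, put $R^u=R_k^u$. The map $R^u/R^u_{(k+1)}\to R_k$ has a section. Let $R_{k+1}\subset R^u$ be the preimage of this section, with a tail given by (T1). The ring $R^u$ is the sum of $R_{k+1}$ and an ideal killed by $J$. Therefore $(R_{k+1})_{(k+1)}=R^u_{(k+1)}$, and the quotient is $R_k$.

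Let $R'\to R_{k+1}$ be a surjection in $\sT_{k+1}$. The preimage in $R'$ of a section of $R'/R'_{(k+1)}\to R_k$ is an extension of $R_k$ by an $A$-module. It receives a map from $R^u$, and hence from $R_{k+1}$. The composite endomorphism of $R_{k+1}$ is the identity modulo $J^2+(t)$. It is therefore surjective, hence bijective, and $R_{k+1}$ is projective.

{\it 4)} Choose compatible surjections from a polynomial ring $\Lambda_0[x,t]$ onto the $R_k$. Let $D$ be the completion of this ring along the ideal of $A$. Then $B=\varprojlim R_k$ is a quotient $D/\fb$ with $B/B_{(k+1)}=R_k$, and it is a chart.
\end{proof}

We keep the presentation $B=D/\fb$. The ring $D$ is regular and excellent. We write $\hO$ for the finitely generated module of continuous differentials of $B$ over $\Lambda$, and $\Der(B,N)=\Hom(\hO,N)$.

\begin{lemma}\label{base}
Let $B$ be a chart. Each of the following is a chart, with the same $s_i$.
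\begin{enumerate}
\item For $A\to A'$ smooth, the complete formally smooth $B$-algebra $B'$ lifting $A'$.
\item For $z\in\Lambda_0$ defining a point $c\in T$, the completion $B'$ of $B$ along $(J,z)$. Here the family is over $A'=A/z$, and the local deformation of $\sX_c$ is over $\C[[z,t]]$.
\item For a homomorphism $\Lambda\to\Lambda'=\Lambda_0[[t']]$ sending $(t)$ into $(t')$, the ring $B\widehat\otimes_\Lambda\Lambda'$, with the induced local deformation.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first two cases, let $R$ be a thickening of $A'$. Then $R\times_{A'}A$ is a thickening of $A$ with the same ideal, the same tails and the same obstruction class. A morphism $B'\to R$ gives a morphism $B\to R\times_{A'}A$. Conversely, the latter extends to $B'$, compatibly with a given extension to a quotient of $R$. This holds by formal smoothness in the first case and by continuity in the second. Properties (C1)--(C3) follow. In the third case, a thickening over $\Lambda'$ is one over $\Lambda$ with the same tails.
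\end{proof}

Choose cocycles $c_i\in\ff^2(A)$ representing the $o_i$, and a lift $\alpha$ over $R_1=B/B_{(2)}$ with curvature $\sum c_is_i$. A derivation $v$ from $B$ to an $A$-module $I$ factors through $R_1$. Applying it to the curvature gives
\begin{equation}\label{KS}
 d_{\alpha_0}(v\alpha)=\sum c_i\,v(s_i).
\end{equation}
We denote the class of $v\tau$ by $\kappa(v)\in H^1\fh(I)$.

\begin{lemma}\label{tangent}
The map $\kappa:\Der(B,I)\to H^1\fh(I)$ is surjective. The map $\Der(B,I)\to I^m$, $v\mapsto(vs_i)$, has kernel $\Der(A,I)$. Its image is the preimage of $\partial H^1\fh(I)\subset\Ob\otimes I$.
\end{lemma}
\begin{proof}
For a cocycle $x$, give $R_1\oplus I$ the tail $\tau+x$. Applying (C1) to its projection onto $R_1$ gives $v$ with $\kappa(v)=[x]$. If $\partial x=\sum o_i\otimes v_i$, then (C3) gives a derivation sending $s_i$ to $v_i$. The opposite inclusion is (\ref{KS}), and the description of the kernel follows from (C2).
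\end{proof}

\subsection{The perfect locus}

Choose compatible representatives of the tails on the $B/J^k$. By Lemma \ref{lift}, $H_A$ lifts to a complex $H$ of finite free $B$-modules, with natural quasi-isomorphisms $H\otimes N\to\fh(N)$ for all $B$-modules $N$ killed by a power of $J$. For finitely generated $N$, the Artin--Rees lemma gives
\begin{equation}\label{limit}
 H^i(H\otimes N)=\varprojlim H^i\fh(N/J^kN).
\end{equation}

\begin{definition}
Let $\fa\subset B$ be the ideal of elements $b$ such that $b\cdot1$ is a coboundary in every $\fh(B/J^k)$. The perfect locus is $B^\circ=\spec B\setminus V(\fa)$.
\end{definition}

By (\ref{limit}), $\fa$ kills $H^*(H\otimes N)$ for all $N$, and it is the annihilator of $1\in H^0(H)$. It follows that $B^\circ$ is the set of primes $\fp$ for which $H\otimes k(\fp)$ is exact. In particular, its formation commutes with the base changes of Lemma \ref{base}. A point $e\in S$ lies in $B^\circ$ exactly when the identity of $E_e$ factors through a perfect complex, that is, when $E_e$ is perfect.

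\begin{lemma}\label{regular}
On $B^\circ$, the ideal $\fb$ is locally generated by elements whose Jacobian in the variables $x$ has full rank. Thus $B^\circ$ is regular, $\hO$ is locally free on it of rank equal to the relative dimension over $\Lambda$, and coordinates of $\Lambda$ cut it transversally.
\end{lemma}
\begin{proof}
Let $b\in\fa$, and let $N_k$ be the kernel of $D/(\fb^2+J^k)\to B/J^k$. Push this extension out along $b:N_k\to N_k$. The obstruction to lifting the tail is multiplied by $b$, so it vanishes. By (C1), $B$ maps to the pushout. The difference of the two resulting maps from $D$ is a $\Lambda$-derivation $D\to N_k$ whose restriction to $\fb$ is $b$ times the projection.

Put $N=\fb/\fb^2$. By Artin--Rees, the $N_k$ are cofinal with the $N/J^kN$, and the cokernel of $\Der(D,N)\to\Hom(N,N)$ is the limit of the corresponding cokernels with values in $N/J^kN$. So $b\cdot\mathrm{id}_N$ is induced by a derivation. After inverting $b$, the conormal map of $\fb$ is therefore split injective.
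\end{proof}

\section{The virtual class.}

\subsection{Construction}

Let $Z$ be the sum of the closures in $\spec B$ of the components of $B^\circ$. Put $\zeta=t_1^!\cdots t_r^!Z$, a cycle on $\spec B/(t)$. For a subvariety $W\subset\spec B/(t)$, the functions $s_i$ embed the normal cone $C_{S\cap W}W$ in $S\times\mathbb{A}^m$. If $\zeta=\sum n_WW$, define
\[
 \mathfrak{c}=\sum n_W\,[C_{S\cap W}W].
\]
By Proposition \ref{chart} and Lemma \ref{model}, this cycle depends only on $E$, $\sU$ and the surjection $A^m\to\Ob$. A change of basis in $A^m$ changes the $s_i$ linearly. Adjoining a generator $o_{m+1}=0$ replaces $B$ by $B[[s_{m+1}]]$ and $\mathfrak{c}$ by $\mathfrak{c}\times\mathbb{A}^1$. Closures, divisors and normal cones commute with the flat base change of Lemma \ref{base}(1), so $\mathfrak{c}$ is compatible with smooth pullback.

Now let $M$ be admissible, and choose a vector bundle $V$ surjecting onto $\Ob$. The local cycles glue to a cycle $\mathfrak{c}_V$ on $V$. If $V'\to V$ is surjective, $\mathfrak{c}_{V'}$ is the pullback of $\mathfrak{c}_V$. Any two choices of $V$ are dominated by a third, so the following is independent of $V$.

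\begin{definition}
The virtual class is $[M/T]^{\vir}_{\sU}=0_V^!\,\mathfrak{c}_V\in A_*(M)$. We omit $T$ when it is a point, and $\sU$ when $r=0$.
\end{definition}

By Jouanolou's trick there is a vector bundle torsor $p:S\to M$ with $S$ affine. It is admissible, and $p^*$ is bijective on Chow groups. A single chart for $S$ therefore computes the class:
\begin{equation}\label{global}
 p^*[M/T]^{\vir}_{\sU}=s^!\,t^!\,[Z].
\end{equation}
In particular, the class does not depend on the coordinates $t$.

\begin{proof}[Proof of Theorem \ref{A}]
Invariance under equivalences is part of Lemma \ref{model}. For the other statement we may assume that $E$ is perfect, and replace $M$ by $S$. Then $\fh$ is acyclic, $\Ob=\mathcal{E}xt^2(E,E)$, and $B$ is formally smooth by Lemma \ref{regular}. By Lemma \ref{tangent}, $ds:A^m\to\hO\otimes A$ is a perfect obstruction theory with obstruction sheaf $\Ob$. Its virtual class is $s^![\spec B]$.

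It remains to see that the virtual class of a perfect obstruction theory depends only on its obstruction sheaf. By Siebert's formula \cite{Siebert}, it depends only on $S$ and on the rank and Chern classes of the virtual tangent bundle $T^{\vir}$. For $f:Y\to S$ with $Y$ smooth,
\[
 f^*T^{\vir}=[\mathcal{H}om(f^*\Omega_S,\sO_Y)]-[f^*\Ob]\in K_0(Y).
\]
Proper pushforwards from such $Y$ generate $A_*(S)$, so this determines the Chern class operators.
\end{proof}

\subsection{Deformation invariance}

\begin{proof}[Proof of Theorem \ref{B}]
Independence of $U$ is part of Lemma \ref{model}. If $\sU$ is trivial and $B_0$ is a chart for $r=0$, then $B_0[[t]]$ is a chart by Lemma \ref{base}(3). It has the same cycle $\zeta$.

We prove the specialization formula for an arbitrary local deformation $\sU$ of $\sX$. Shrink $T$ so that $c$ is defined by a function $z$. Let $B'$ be the completion in Lemma \ref{base}(2), with cycle $Z'$. Then $Z'$ is the flat pullback of $Z$, and $B'/z=B/z$. Hence $z^!Z=z^!Z'$. Gysin maps commute, so
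\[
 z^!s^!t^![Z]=s^!t^!z^![Z'].
\]
By (\ref{global}), this says that $c^![M/T]^{\vir}_{\sU}$ is the class of $M_c$ for the induced local deformation over $\C[[z,t]]$. The theorem is the case $r=0$.
\end{proof}

Let $T$ be a point. A \emph{discriminant} of $\sU$ is an element $\delta\in\Lambda$ that lies, on each affine open set, in the radical of the $n$th Fitting ideal of $\widehat\Omega_{\sU/\Lambda}$. We call $\sU$ a \emph{local smoothing} if it has a non-zero discriminant.

\begin{theorem}\label{smoothing}
Let $\sU'$ be the pullback of $\sU$ along a local homomorphism $\phi:\C[[t]]\to\C[[t']]$. If $\phi(\delta)\ne0$ for some discriminant $\delta$, then $[M]^{\vir}_{\sU'}=[M]^{\vir}_{\sU}$.
\end{theorem}
\begin{proof}
Let $Z''$ be the cycle of the chart $B[[t']]$. Put $f_i=t_i-\phi(t_i)$, so that $B'=B[[t']]/(f)$ is a chart for $\sU'$, with cycle $Z'$. Since $(t,t')=(f,t')$,
\[
 t^![Z]=t^!\,t'^{\,!}[Z'']=t'^{\,!}f^![Z''].
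\]
By Lemma \ref{disc}, the open set $\delta\ne0$ lies in the perfect locus. By Lemma \ref{regular}, $f^![Z'']$ and $[Z']$ agree there. Their difference therefore comes from a class $y$ on the zero locus of $\phi(\delta)$.

If $\phi(\delta)$ is a unit, then $y=0$. Otherwise choose the coordinates $t'$ so that $\phi(\delta)$ is not identically zero on the last axis. Intersecting $y$ with the other coordinates gives a class on whose support the last coordinate vanishes. Hence $t'^{\,!}y=0$. Now apply $s^!$.
\end{proof}

Combining this with the preceding proof gives invariance in families of local smoothings. Suppose that $\sU$ is a local deformation of $\sX$ over a curve, with a discriminant whose restriction to $c$ is non-zero. Then $c^![M/T]^{\vir}_{\sU}=[M_c]^{\vir}_{\sU|_c}$.

\subsection{Examples}

\begin{example}
If $\Ob=0$, we can take $m=0$ and $B=A$. Then $[M]^{\vir}$ is the fundamental class of the closure of the perfect objects. For the compactified Jacobian of an integral Gorenstein curve, this is the closure of the Jacobian.
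\end{example}

\begin{example}\label{cone}
Let $X\subset\mathbb{P}^7$ be the cone over the del Pezzo surface of degree six. It is a degeneration both of $(\mathbb{P}^1)^3$ and of the flag threefold, since each has this surface as a hyperplane section. Let $M=X$ parametrize skyscraper sheaves. On a smooth Fano threefold $Y$ the obstruction bundle is $\bigwedge^2T_Y$, whose Euler number is $c_1c_2-c_3=24-\chi(Y)$. By Theorem \ref{B}, the two local smoothings of the vertex give classes of degrees $16$ and $18$. So the dependence on $\sU$ cannot be removed.
\end{example}

For nodes, the canonical class already computes the invariants of a smoothing.

\begin{proposition}
Let $X$ be a threefold with only ordinary double points, and $\sU$ a one-parameter local deformation with regular total space. Then $[M]^{\vir}_{\sU}=[M]^{\vir}$.
\end{proposition}
\begin{proof}
The two cycles $\zeta$ agree on $B^\circ$, by Lemma \ref{regular}. It suffices to show that no component of $Z\cap V(t)$ lies outside $B^\circ$. Complete at a closed point $e$. The argument of Lemma \ref{base}(2) shows that $\widehat B_e$ is versal for deformations of the tail of $E_e$ over Artinian $\C[[t]]$-algebras. Versal rings agree after adjoining variables, so we may use any one of them. As in Lemma \ref{model}, we may also compute tails on the complete local rings $\C[[x,y,z,w,t]]/(q-t)$, where $q=xy-zw$.

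Consider one node, and let $K$ be the spinor matrix factorization of $q$. By Kn\"orrer periodicity \cite{Knorrer}, the tail is equivalent to $K\otimes\C^{a|b}$, and the two-periodic algebra $\End(\C^{a|b})$ maps quasi-isomorphically to its tail algebra. A versal family is therefore $d_K\otimes1+1\otimes\phi$, with $\phi$ odd and $\phi^2=-t$. Over $t=0$ it is perfect exactly when $\phi$ is exact. If $a\ne b$ the perfect locus is empty. If $a=b$, the square-zero $\phi$ of rank $j$ form a locus of dimension $j(2a-j)$, and $\phi$ is exact when $j=a$. So $Z\cap V(t)$ has pure dimension $a^2$, while the non-perfect locus has smaller dimension. For several nodes, take the product over $\C[[t]]$.
\end{proof}

\section{Calabi--Yau threefolds.}\label{CY}

We assume the hypotheses of Theorem \ref{C}. Thus $T$ is a point, $r\le1$, and a volume form on $X$ is given, with an extension over $\sU$. Since $M$ is a fine moduli space, $v\mapsto v\alpha_0$ identifies $\Der(A,I)$ with $H^1\fg(I)$.

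The supertrace and the volume form give a map $\Tr:H^3\ff(I)\to I$. The duality (\ref{duality}) is induced by the pairing $(x,y)\mapsto\Tr(xy)$ between $\ff$ and $\fg$. It identifies $\Ob=H^{-1}(Q_{\sO})$ with $\Omega_M$, by
\begin{equation}\label{Ob}
 \langle c,v\rangle=\Tr(c\cdot v\alpha_0).
\end{equation}

\subsection{The pairing on tails}

Let $N$ be a module over $R=B/J^k$. Lift the tail to $\beta\in\fg^1_{\sU}(R)$, with curvature $F\in\ff^2_{\sU}(R)$. Use a superscript $\Sigma$ for the kernel of restriction to $U\setminus\Sigma$. The tail algebra is acyclic on $U\setminus\Sigma$, so $\fh^\Sigma(N)\to\fh(N)$ is a quasi-isomorphism.

Given a cocycle in $\fh^\Sigma(N)$ of degree two, lift it to $x\in\fg_{\sU}^\Sigma(N)$. Then $d_\beta x\in\ff_{\sU}^\Sigma(N)$. The supertrace kills commutators with elements of $\ff_{\sU}$, and $d_\beta^2=[F,-]$. Hence $\str(d_\beta x)$ is closed, and its class in $H^3_\Sigma(\sU,\sO\otimes N)$ is independent of all choices. Since $\Sigma$ is proper, the volume form and the Grothendieck trace send this group to $N$. We obtain a natural map
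\[
 \lambda:H^2\fh(N)\to N.
\]
If $N$ is an $A$-module and $x\in\fg^2(N)$ is closed modulo $\ff$, then $\lambda(x)=\Tr(d_{\alpha_0}x)$.

By (\ref{limit}) and passage to filtered colimits, $(x,y)\mapsto\lambda(xy)$ extends to natural pairings
\[
 H^i(H\otimes N)\times H^{2-i}(H\otimes N')\to N\otimes_BN'
\]
for all $B$-modules. In the same way $\kappa$ extends to $\Der(B,N)\to H^1(H\otimes N)$. For derivations with values in a $B$-algebra, put $\varpi(v,v')=\lambda(\kappa(v)\kappa(v'))$. This form is given by an element of $\hO\otimes\hO$. We will use the following observation twice.

\begin{lemma}\label{torsion}
Let $O$ be a $B$-algebra which is a domain, and whose generic point maps to $B^\circ$. Then the $O$-valued pairing on $H^*(H\otimes O)$ is zero.
\end{lemma}
\begin{proof}
The pairing is $O$-bilinear, and the cohomology modules are torsion.
\end{proof}

\subsection{The dimension of the cycle}

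\begin{proposition}\label{dim}
The cycle $\zeta$ has pure dimension $m$.
\end{proposition}
\begin{proof}
Take a component of $Z$, of dimension $d+r$. We must show $d=m$. Since $B$ is complete, the component contains a closed point $e\in S$. Write $\ff_e,\fg_e,\fh_e$ for the complexes with coefficients in its residue field, and $h=\dim H^1\fh_e$.

The trace pairs $H^i\ff_e$ perfectly with $H^{3-i}\fg_e$. If $y$ comes from $\fg_e$, then $\lambda(xy)=\Tr(\partial x\cdot y)$, and similarly with the roles exchanged. By the five lemma, $H^i\fh_e$ is paired perfectly with $H^{2-i}\fh_e$. The same formula shows that $\ker\partial\subset H^1\fh_e$ is its own orthogonal. Thus $\partial$ has rank $h/2$ on $H^1\fh_e$. Since $\Ob=\Omega_S$, Lemma \ref{tangent} gives
\[
 \dim\Der(B,\C)=m+h/2.
\]

Choose an arc $B\to O=\C[[u]]$ in our component, centered at $e$, with generic point in $B^\circ$. The complex $H\otimes O$ is a sum of complexes $O\xrightarrow{u^a}O$. Let $\rho_i$ be the number of these in degrees $i,i+1$ with $a>0$. Then $\dim H^i\fh_e=\rho_{i-1}+\rho_i$, and the image $L^i$ of $H^i(H\otimes O)$ in $H^i\fh_e$ has dimension $\rho_{i-1}$. By Lemma \ref{torsion}, $L^i$ is orthogonal to $L^{2-i}$, so $\rho_{1-i}\le\rho_i$. Taking $i=0$ and $i=1$ gives $\rho_0=\rho_1$. Hence $\dim L^1=h/2$.

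By Lemma \ref{regular}, the derivations $v\in\Der(B,\C)$ that lift to $O$ form a space of dimension $d$. We claim that this space is $\kappa^{-1}(L^1)$. One inclusion is clear. If $\kappa(v)\in L^1$, lift the cocycle $v\tau$ to a cocycle $x\in\fh^1(O/u^k)$. Put $R=B/J^k$ and apply (C1) to
\[
 (R\oplus O/u^k,\ \tau+x)\longrightarrow(R\oplus\C,\ \tau+v\tau).
\]
This lifts $v$ to $O/u^k$. For large $k$ it follows that $v$ kills the torsion of $\hO\otimes O$, so $v$ lifts to $O$. This proves the claim. Since $\kappa$ is surjective, $d=(m+h/2)-h/2=m$.
\end{proof}

\subsection{The cone is Lagrangian}

\begin{lemma}\label{isotropic}
The form $\varpi$ vanishes on the generic tangent space of each component $W$ of $\zeta$.
\end{lemma}
\begin{proof}
For $r=0$ this is Lemma \ref{torsion}. For $r=1$ we use the usual argument for specializing an isotropic variety. The subvariety $W$ is a divisor in a component of $Z$. Let $O$ be a discrete valuation ring of the normalization of that component lying over $W$, and let $\pi$ be a uniformizer.

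In characteristic zero, the continuous differentials over $\C$ of an integral quotient of $D$ have generic rank equal to its dimension \cite[\S30]{Matsumura}. Those of $O$ thus have rank $m+1$. They are generated by $d\pi$ and lifts of a basis of the $m$-dimensional space of differentials of the residue field. So they are free on these elements. Any tangent vector to $W$ therefore lifts to a derivation $v$ of $O$ with $v\pi=0$.

Write $t=w\pi^a$ with $w$ a unit. Then $vt\in(t)$, and $\pi\partial_\pi t$ is a unit multiple of $t$. Subtracting a multiple of $\pi\partial_\pi$ from $v$, we arrange $vt=0$ without changing $v$ modulo $\pi$. Now $v\in\Der(B,O)$, and Lemma \ref{torsion} applies to any two such lifts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Embed $M$ as a closed subscheme of a smooth variety $G$, and take $V=\Omega_G|_M\to\Omega_M=\Ob$. By Proposition \ref{dim}, $\mathfrak{c}_V$ is a conic cycle of dimension $\dim G$ in $T^*G$. In particular the virtual class is a zero-cycle. We claim that each component is the conormal variety of its image $Y\subset M$. By dimension, it is enough to show that its generic covector $\xi$ annihilates $TY$.

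Work in a chart. The component belongs to $C_{S\cap W}W$ for some component $W$ of $\zeta$. If $W\subset S$, then $\xi=0$. Otherwise its projectivization is dominated by a prime divisor in the normalized blow-up of $W$ along $S\cap W$. Completing at this divisor gives $\gamma:B\to K[[u]]$, with $K$ finitely generated over $\C(Y)$. We have $\gamma(t)=0$ and
\[
 \gamma(s_i)=a_iu^p+\cdots,\qquad p\ge1,\qquad \xi=\sum a_io_i\ \text{ up to a scalar}.
\]
Let $\theta$ be a derivation of $K$ over $\C$, acting on coefficients. By Lemma \ref{isotropic}, $\varpi(\partial_u\gamma,\theta\gamma)=0$. Let $v_1,v_2$ be the reductions of these two derivations to the $A$-module $K[u]/u^p$. Then $v_1s_i=pa_iu^{p-1}$ and $v_2s_i=0$. By (\ref{KS}) and (\ref{Ob}),
\[
 0=\Tr d_{\alpha_0}(v_1\alpha\cdot v_2\alpha)=p\,u^{p-1}\Tr\Big(\sum a_ic_i\cdot\theta\alpha_0\Big)=p\,u^{p-1}\langle\xi,\theta\rangle.
\]
Every derivation of $\C(Y)$ extends to $K$, so the claim follows.

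Thus $\mathfrak{c}_V=\sum n_Y[T^*_YG]$. Define
\[
 \nu_{\sU}=\sum(-1)^{\dim Y}n_Y\,\mathrm{Eu}_Y,
\]
where $\mathrm{Eu}_Y$ is the local Euler obstruction. The subvarieties $Y$ and the multiplicities $n_Y$ do not change when $V$ is enlarged, so this function is independent of $G$. Over the perfect objects, $\mathfrak{c}_V$ is locally the normal cone of $M$ in a smooth formal scheme, and the formula is the definition of Behrend's function. For projective $Y$, the index formula of MacPherson and Kashiwara states that $\deg0^![T^*_YG]=(-1)^{\dim Y}\chi(Y,\mathrm{Eu}_Y)$; see \cite[\S\S1, 4]{Behrend}. Summing over $Y$ proves the theorem.
\end{proof}

\appendix
\section{Properties of the tail algebra}

\begin{proof}[Proof of Proposition \ref{finite}]
Surjectivity follows from the same property of $\TW$. On an affine open set, the local versions of $\fg(I)$ and $\ff(I)$ compute $\Ext(E,E\otimes^LI)$ and $\varinjlim\Ext(E,E_k\otimes I)$. Both commute with localization, since $E$ is pseudo-coherent. The cohomology groups of the local quotients therefore form quasi-coherent sheaves $\mathcal{H}^q$. These vanish off $\Sigma$, because $E$ is perfect there. Filtering by the dimension of the simplices gives spectral sequences with finitely many columns. They have $E_2=H^p(\sX_A,\mathcal{H}^q)$ for $\fg/\ff$ and $E_2=H^p(U_A,\mathcal{H}^q)$ for $\fh$. These agree.

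Represent $Q_{\sO}$ by a bounded above complex $Q$ of finite free modules. The universal morphism $E\to E\otimes Q$ gives a chain map $Q^\vee\to\fg(A)$. Choose also a bounded above finite free resolution $F\to\ff(A)$. By (\ref{duality}), $Q^\vee\otimes I\to\fg(I)$ and $F\otimes I\to\ff(I)$ are quasi-isomorphisms for all $I$. The map $F\to\fg(A)$ lifts to $Q^\vee$ up to homotopy. Take $H_A$ to be the cone of this lift.
\end{proof}

\begin{lemma}\label{lift}
For a chart $B$, the complex $H_A$ lifts to a complex $H$ of finite free $B$-modules with compatible maps $H/J^k\to\fh(B/J^k)$. These induce quasi-isomorphisms $H\otimes N\to\fh(N)$ for all $B/J^k$-modules $N$.
\end{lemma}
\begin{proof}
Given the differential and the map modulo $J^k$, lift both arbitrarily modulo $J^{k+1}$. Put $I=J^k/J^{k+1}$. The failure of the two required identities is a cocycle in $\Hom(H_A,C)$, where $C$ is the cone of $H_A\otimes I\to\fh(I)$. For finitely generated $N$ we have $\fh(I)\otimes N=\fh(I\otimes N)$, so $C\otimes N$ is acyclic. That is, $C$ is pure acyclic. Every chain map from a complex of projective modules to a pure acyclic complex is null-homotopic \cite[Theorem 3.6]{Emmanouil}. The cocycle is thus a coboundary, and the lifts can be corrected. The last statement follows by filtering $N$ by powers of $J$.
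\end{proof}

\begin{lemma}\label{model}
The category $\sT$, the classes $\ob$ and the ideal $\fa$ do not depend on the cover or the resolution, and are unchanged by shrinking $U$. If $T$ is a point and $r=0$, they are preserved by any equivalence of dg categories $\mathrm{Perf}(X)\simeq\mathrm{Perf}(X')$ carrying one family to another.
\end{lemma}
\begin{proof}
By a \emph{comparison} we mean a homomorphism of diagrams $(\fg\to\fh)\to(\fg'\to\fh')$ that is natural in the coefficients, preserves $\alpha_0$, and is a quasi-isomorphism for coefficients in any $A$-module. By filtering, it is also a quasi-isomorphism on the complex $\fh(J)$ twisted on the two sides by any two tails. A gauge equivalence $1+y$ is a solution of an inhomogeneous linear equation in this complex. Hence a comparison is injective on tails. It is surjective by (T2) and induction on the order of nilpotence. It plainly preserves $\ob$ and $\fa$.

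Enlarging the cover and shrinking $U$ give comparisons, by the proof of Proposition \ref{finite}. Two resolutions are related by a homotopy equivalence $f:P\to P'$ of semifree dg modules. Consider the upper triangular endomorphisms of the cone of $f$, twisted by its differential. They project onto the endomorphisms of $P$ and of $P'$. The kernels are the cones of composition with $f$, and are contractible, also modulo $\ff$. So both projections are comparisons. The resulting identification of the groups $H^2\ff$ is conjugation by $f$, which is compatible with (\ref{duality}).

For $r=0$ take $U=X$. The definitions then make sense for a semifree module over any dg category, with $\ff$ the ideal of maps into finite sums of representable modules. The preceding argument applies unchanged. A quasi-fully faithful dg functor also gives a comparison, since induction along it is fully faithful on derived categories. An equivalence $\mathrm{Perf}(X)\simeq\mathrm{Perf}(X')$ gives such functors from $\sA$ and $\sA'$ to a common dg category, over which the two resolutions become homotopy equivalent.
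\end{proof}

\begin{lemma}\label{disc}
If $\delta$ is a discriminant of $\sU$, then a power of $\delta$ lies in $\fa$.
\end{lemma}
\begin{proof}
Let $R=B/J^k$. We need a power of $\delta$, independent of $k$, that kills $H^*\fh(R)$. The finite filtration by simplices has quotients that are dg modules over the tail algebras of the individual simplices. Each of these algebras is quasi-isomorphic to its restriction to a vertex. So we may work on a single affine open set of $\sU$, with complete coordinate ring $O$. There the tail is an ordinary differential in degrees $\ll0$. Since $E$ has finite Tor-amplitude over $A$, a truncation of it is a projective resolution of a finite $O_R$-module $N$ that is flat over $R$.

The ring $O^e=O\widehat\otimes_\Lambda O$ is Cohen--Macaulay, and its diagonal ideal has height $n$. After inverting $\delta$, this ideal is locally generated by $n$ elements, hence by a regular sequence. Let $Y$ be the $n$th syzygy in a finite-rank free resolution of $O$ over $O^e$. Then $Y[1/\delta]$ is projective, so some $\delta^a\cdot\mathrm{id}_Y$ factors through a free module.

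Base change this resolution to $R$ and tensor it with $N$. The result is a flat resolution of $N$, with terms sums of $O_R\otimes_RN$. It shows that $\delta^a$ kills $\Tor_{n+1}^{O_R}(N,-)$. Let $N'$ be the $n$th syzygy of $N$ in the tail. The endomorphisms of $N'$ modulo those factoring through a projective module form the group $\Tor_1(N',N'')$, where $N''$ is the Auslander transpose of $N'$. Thus $\delta^a\cdot\mathrm{id}_{N'}$ factors through a projective module, and $\delta^a$ is null-homotopic on the tail. The exponent $a$ depends only on $O$.
\end{proof}

\end{document}
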